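\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Ll}{\mathcal L}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}

\title[Stable algebraic families and Latt\`es factors]{Stable algebraic families of endomorphisms of $\P^k$ and flexible Latt\`es factors}
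\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend McMullen's rigidity theorem to every dimension: a stable algebraic family of endomorphisms of $\P^k$ is isotrivial or has a flexible Latt\`es factor. We also give a necessary and sufficient algebraic condition for stability, and we classify the stable algebraic families of $\P^2$. As a consequence, maps without a Latt\`es factor are determined by their multipliers up to finitely many choices, and those which are postcritically finite satisfy Thurston rigidity.
\end{abstract}

\maketitle

{\small\noindent\emph{Key Words}: holomorphic dynamics, dynamical stability, rigidity, multipliers, Latt\`es maps.}

\section{Introduction and results}

This paper determines which algebraic families of endomorphisms of $\P^k$ have no bifurcations. We show that such a family can be non-trivial only if it comes with a varying abelian variety.

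Stability of rational maps was introduced by Lyubich \cite{Ly} and Ma\~n\'e--Sad--Sullivan \cite{MSS}. By DeMarco \cite{DeM}, it amounts to the harmonicity of the Lyapunov exponent. The basic global result of the theory is due to McMullen \cite{Mc}: a stable family parametrized by a quasi-projective variety is isotrivial or consists of flexible Latt\`es maps. It follows that any other rational map is determined by its multipliers up to finitely many choices. McMullen's proof rests on Thurston's rigidity theorem for postcritically finite maps \cite{DH}. Another proof, based on homoclinic orbits, was found by Ji and Xie \cite{JX}.

In higher dimension, the local theory was built by Berteloot, Bianchi and Dupont \cite{BBD} and by Bianchi \cite{Bi}, and was completed in \cite{BB,BJX}. A family is \emph{stable} if the sum $L(\lam)$ of the Lyapunov exponents of the equilibrium measure is pluriharmonic. Equivalently, it has no Misiurewicz parameter, or the repelling cycles of the Julia set move holomorphically. Much less is known globally. Hutz \cite{Hu} constructed families with constant multipliers and conjectured a version of McMullen's theorem. Gauthier, Taflin and Vigny \cite{GTV} proved that the multiplier map has finite fibres outside some proper algebraic subset, which answers the first part of \cite[Question 19.4]{DoS}; they left open the description of this subset. Ingram \cite{In} proved rigidity for a special class of postcritically finite maps. For the parallel problem for H\'enon maps, see Cantat--Dujardin \cite{CD}.

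An \emph{algebraic family} is a morphism $f(\lam,z)=(\lam,f_\lam(z))$ of $\Lambda\times\P^k$, where the $f_\lam$ have degree $d\ge2$ and $\Lambda$ is a smooth irreducible complex quasi-projective curve. Larger parameter spaces are treated by restricting to curves. The family is \emph{isotrivial} if all the $f_\lam$ are conjugate. We also regard $f$ as a single endomorphism of $\P^k$ over the algebraic closure $\K$ of $\C(\Lambda)$.

\begin{defi}
Let $f$ be an endomorphism of degree $d$ of $\P^k$, over $\C$ or $\K$. A \emph{Latt\`es factor} of $f$ is a dominant rational map $\pi:\P^k\dashrightarrow A/G$ with $\pi\circ f=\ell\circ\pi$, where
\begin{enumerate}
\item $A$ is an abelian variety of positive dimension and $G$ is a finite group of affine automorphisms of $A$;
\item $\ell$ is induced by an affine map $\phi$ of $A$ which multiplies by $d$ some $G$-invariant ample numerical class.
\end{enumerate}
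If $\pi$ is an isomorphism, $f$ is a \emph{Latt\`es map}. Over $\K$, the factor is \emph{flexible} if $A$ cannot be defined over $\C$.
\end{defi}

A flexible Latt\`es factor specializes to a Latt\`es factor of $f_\lam$ for all but finitely many $\lam$, with an abelian variety that varies with $\lam$. Here is our main result.

\begin{main}\label{A}
Let $k\ge1$. A stable algebraic family of endomorphisms of $\P^k$ is isotrivial or has a flexible Latt\`es factor.
\end{main}

When $k\ge 2$, having such a factor does not force stability. The exact condition uses a relative version of Thurston's parabolic orbifolds. Let $\pi:\P^k\dashrightarrow Y$ be a dominant rational map with $\pi\circ f=g\circ\pi$ for some rational map $g$. Take its Stein factorization, and let $Z$ be the normalization of the closure in $\P^k$ of the generic fibre. Then $f$ induces a finite surjective morphism of schemes $Z\to Z$. We write $e(D)$ for its ramification index along a prime divisor $D$.

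\begin{defi}
The map $f$ is \emph{parabolic along the fibres} of $\pi$ if there is a function $\nu$ from the prime divisors of $Z$ to $\{1,2,\dots,\infty\}$, equal to $1$ on all but finitely many of them, such that
\begin{equation}\label{eq_nu}
\nu(f(D))=e(D)\,\nu(D)\quad\text{for every }D.
\end{equation}
\end{defi}

If $k=1$ and $Y$ is a point, these are the power, Chebyshev and Latt\`es maps. If $\dim Y=k$, the condition is empty.

\begin{main}\label{B}
An algebraic family $f$ is stable if and only if there are a complex variety $Y$, a rational self-map $g$ of $Y$ defined over $\C$, and a dominant rational map $\pi:\P^k_\K\dashrightarrow Y_\K$ such that $\pi\circ f=g\circ\pi$ and $f$ is parabolic along the fibres of $\pi$.
\end{main}

For instance, let $[P_\lam:Q_\lam]$ be a flexible Latt\`es family and $[R:S]$ any rational map of the same degree. The family $[P_\lam(x,y):Q_\lam(x,y):R(z,w):S(z,w)]$ on $\P^3$ is stable, with $\pi=[z:w]$, and in general it is not postcritically finite. We do not give normal forms for $k\ge3$. In the plane the list is short.

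\begin{main}\label{C}
A non-isotrivial algebraic family of endomorphisms of $\P^2$ is stable if and only if, over $\K$, it is a Latt\`es map or is conjugate to $[P(x,y):Q(x,y):z^d]$, where $[P:Q]$ is a flexible Latt\`es map of $\P^1$.
\end{main}

The \emph{Jacobian spectrum} of an endomorphism $f$ is the sequence of the multisets $\{\det D_pf^n: f^n(p)=p\}$, $n\ge1$.

\begin{maincor}\label{D}
Let $k\ge1$ and $d\ge2$.
\begin{enumerate}
\item Only finitely many conjugacy classes of endomorphisms of $\P^k$ of degree $d$ without a Latt\`es factor have a given Jacobian spectrum.
\item An algebraic family of postcritically finite maps is isotrivial or has a flexible Latt\`es factor. A postcritically finite map without a Latt\`es factor is conjugate to a map defined over $\overline\Q$.
\item In a non-isotrivial stable algebraic family, the smallest Lyapunov exponent of every map equals $\frac12\log d$.
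\end{enumerate}
\end{maincor}

The proof has three steps. In a stable algebraic family the multipliers are constant. In Section \ref{s3} we deduce that the canonical bundle has an invariant rational connection along the smallest distribution containing the motions of the repelling cycles. The local part of this argument follows the homoclinic method of \cite{JX} and the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}. The main point is to show that the resulting local objects are algebraic.

In Section \ref{s4}, the residues of the connection give the function $\nu$, and we show that the periodic fibres are uniformized by virtually nilpotent groups. Deck groups of Poincar\'e maps were used in a similar way by Dinh and Sibony \cite{DS1}, and the growth estimate imitates the classical one for expanding maps \cite{Gr}. Under hypotheses on singularities that are not available here, finer results on such orbifolds are due to Moraga, Y\'a\~nez and Yeong \cite{MYY}.

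At this stage, a finite cover of the generic fibre maps non-trivially to a multiplicative group or to an abelian variety. In Section \ref{s5} we exclude the first possibility and turn the second into a flexible Latt\`es factor.

\section{Algebraic families of endomorphisms}

\subsection{Endomorphisms of $\P^k$}

Let $f$ be an endomorphism of $\P^k(\C)$ of degree $d\ge2$ and $F$ a lift to $\C^{k+1}$. The Green function $G_F$ is continuous and psh, $G_F\circ F=dG_F$, and $G_F-\log\|\cdot\|$ is bounded. We denote by $T$ the Green current, by $\mu=T^k$ the equilibrium measure and by $J$ its support, which is totally invariant. Psh functions are locally $\mu$-integrable, so $\mu$ does not charge proper analytic sets. With $C$ the critical set, we put $PC_l=\bigcup_{1\le n\le l}f^n(C)$ and $PC=\bigcup_lPC_l$. Finally, $\mathcal R_n$ is the set of repelling fixed points of $f^n$ in $J$, and $\mathcal R=\bigcup_n\mathcal R_n$. Recall that $f^n$ has $d^{kn}+O(d^{(k-1)n})$ fixed points, counted with multiplicity.

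The first three assertions below can be found in \cite{BD1,BD2,DS2}, and the limit in the last one in \cite{BDM}.

\begin{teo}\label{known}
\begin{enumerate}
\item There is a totally invariant algebraic set $\mathcal E$, contained in some $PC_l$, such that $d^{-kn}(f^n)^*\delta_x\to\mu$ for all $x\notin\mathcal E$.
\item We have $d^{-kn}\sum_{p\in\mathcal R_n}\delta_p\to\mu$, and all Lyapunov exponents of $\mu$ are at least $\frac12\log d$.
\item For every $\eps>0$ there is $l(\eps)$ with the following property. Let $\Delta\Subset\Delta'$ be topological discs in a line not contained in $PC$, with $\Delta'\cap PC_{l(\eps)}=\emptyset$. For large $n$, the map $f^n$ has at least $(1-\eps)d^{kn}$ inverse branches on $\Delta$ whose images avoid the critical set of $f^n$ and have diameter $O(d^{-n/2})$.
\item The sum of the $s$ largest Lyapunov exponents is $\lim_n\frac1{nd^{kn}}\sum_{p\in\mathcal R_n}\log\|\bigwedge^sD_pf^n\|$.
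\end{enumerate}
\end{teo}

\begin{lemma}\label{generic}
\begin{enumerate}
\item If $V$ is a proper algebraic subset, only $o(d^{kn})$ points of $\mathcal R_n$ have an orbit that meets $V$.
\item There is $l_0$ such that, if $x\notin PC_{l_0}$, every open set $U$ meeting $J$ contains, for some $n$, a point of $f^{-n}(x)$ which is not critical for $f^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Segre embedding, the graph of $f^n|_V$ has degree $O(d^{(k-1)n})$ and the diagonal is a linear section. So $V$ contains $O(d^{(k-1)n})$ fixed points of $f^n$, which gives (1).

Take $l_0\ge l(1/2)$ with $\mathcal E\subset PC_{l_0}$, and then $l\ge\max(l_0,l(\mu(U)/2))$. For large $n$ the point $x$ has at least $d^{kn}/2$ non-critical preimages. Since $\mu(PC_l)=0$, one of them, $x'$, is outside $PC_l$. By Theorem \ref{known}(1) and (3), $x'$ has a non-critical iterated preimage in $U$.
\end{proof}

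\subsection{Stable families}

From now on $f$ is an algebraic family. If it is stable, then over every simply connected open subset of $\Lambda$ the sets $\mathcal R_n(f_\lam)$ are parametrized by finitely many disjoint holomorphic graphs \cite[Theorem 4.1]{BB}.

\begin{lemma}\label{constant}
In a stable algebraic family, the eigenvalues of the repelling cycles of the Julia set are locally constant in $\lam$.
\end{lemma}

\begin{proof}
Multiply the characteristic polynomials of $(D_pf_\lam^n)^{-1}$ over $p\in\mathcal R_n(f_\lam)$. The coefficients of the product are bounded holomorphic functions on $\Lambda$, hence constants.
\end{proof}

Let $z=(z_1,\dots,z_k)$ be affine coordinates and $t$ a non-constant rational function on $\Lambda$. We set
\[K^\flat=\C(\Lambda)(z),\qquad K=\K(z),\]
and we fix an algebraic closure $\bar K$ of $K$. We extend $a\mapsto a\circ f$ to a $\K$-automorphism $\sigma$ of $\bar K$. The space $\Omega=\Omega_{K/\C}$ of differentials has the $K$-basis $dt,dz_1,\dots,dz_k$. The map $\sigma$ acts semilinearly on $\Omega$ and on $\bar\Omega=\Omega_{\bar K/\C}=\bar K\otimes_K\Omega$, and it fixes $dt$. A subspace is \emph{invariant} if $\sigma$ maps it into itself, and \emph{periodic} if some power of $\sigma$ does. We write $\jac\in K^\flat$ for the Jacobian of $f$ in the coordinates $z$.

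To use analytic methods we specialize as follows. The data $\Lambda,f,t$ are defined over a countable algebraically closed field $k_0\subset\C$. Fix $\lam_0\in\Lambda(\C)\setminus\Lambda(k_0)$. Evaluation at $\lam_0$ embeds $k_0(\Lambda)$ in $\C$, and this embedding extends to a field isomorphism $\K\simeq\C$. It turns $f$ into $f_{\lam_0}$. By means of the basis $dt,dz_i$, it turns $\Omega$ into the space of rational sections of $T^*(\Lambda\times\P^k)$ over $\{\lam_0\}\times\P^k$. The matrix of $\sigma$ and the form $d\log\jac$ have coefficients in $k_0(\Lambda)(z)$, so they become the usual pull-back and the usual form. When we use this identification we say that we work \emph{at $\lam_0$}. Each $p\in\mathcal R=\mathcal R(f_{\lam_0})$ has a local continuation $p(\lam)$, and we denote by $\xi_p$ the tangent vector at $(\lam_0,p)$ to its graph with $dt(\xi_p)=1$.

\subsection{Invariant spaces of differentials}

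Stability is not needed in this subsection.

\begin{lemma}\label{largest}
Among the periodic subspaces of $\bar\Omega$ which do not contain $dt$ there is a largest one, $\bar\Ii$. It is invariant and defined over $K^\flat$. At $\lam_0$, it annihilates $\xi_p$ for all $p\in\mathcal R$ outside a proper algebraic set.
\end{lemma}

\begin{proof}
Let $\Ss_1,\Ss_2$ be $\sigma^n$-invariant subspaces not containing $dt$. The ratios of their Pl\"ucker coordinates generate a finite extension of $K$ which is stable under $\sigma^n$. At $\lam_0$, the map $f^n$ therefore lifts to a finite cover of $\P^k$ on which both subspaces are defined. Above each $p\in\mathcal R$ there is a periodic point $p'$ of the lift. If $p$ is outside a proper algebraic set, then near $p'$ the cover is \'etale, $\Ss_1$, $\Ss_2$ and $\Ss_1+\Ss_2$ are subbundles, the last fibre is the sum of the first two, and these do not contain $dt$. The return map on the cotangent space at $p'$ preserves these fibres. It has $1$ as a simple eigenvalue, with eigenvector $dt$. So both fibres lie in the sum of the other generalized eigenspaces, which is the annihilator of $\xi_p$. Hence $dt\notin\Ss_1+\Ss_2$. This proves that $\bar\Ii$ exists, and the last assertion.

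By maximality $\sigma\bar\Ii=\bar\Ii$. If $\tau\in\Gal(\bar K/K^\flat)$, then $\tau'=\sigma^{-1}\tau\sigma$ also fixes $K^\flat$, and $\sigma^{-1}(\tau\bar\Ii)=\tau'\bar\Ii$. So $\sigma^{-1}$ permutes the finitely many conjugates of $\bar\Ii$. They are periodic and do not contain $dt$, hence they equal $\bar\Ii$.
\end{proof}

We put $\Ii=\bar\Ii\cap\Omega$ and consider the $\sigma$-stable fields
\[K_0=\{a\in K^\flat: da\in\Ii\},\qquad \kappa=\{a\in\bar K: da\in\bar\Ii+\bar K\,dt\},\qquad K_1=\kappa\cap K.\]
The field $\kappa$ is algebraically closed and Galois invariant, so it is the algebraic closure of $K_1$. Moreover $K_1$ contains $\K$ and is algebraically closed in $K$. Lemma \ref{largest}, applied to the span of the differentials of a subfield, gives the following.

\begin{cor}\label{star}
Let $\C\subset E\subset\bar K$ be a field which is stable under a power of $\sigma$ and over which $t$ is transcendental. Then $E\subset\kappa$.
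\end{cor}

Let $D$ be a prime divisor of $\P^k_\K$, with local ring $\Oo_D$ and uniformizer $x$. We call $D$ \emph{horizontal} if its valuation is trivial on $K_1$, and \emph{vertical} otherwise. Since $K_1$ is algebraic over $\sigma K_1$, the divisors $D$ and $f(D)$ are of the same kind. Let $Q_D\subset\Omega/\Ii$ be the image of the forms regular at $D$. It is a free $\Oo_D$-module, and $\sigma Q_{f(D)}\subset Q_D$.

\begin{lemma}\label{lattice}
\begin{enumerate}
\item The form $dt$ is part of a basis of $Q_D$.
\item If $D$ is vertical, $\sigma Q_{f(D)}$ generates $Q_D$.
\item If $D$ is horizontal and $a\in\kappa^*$, then $da/a\in(\Oo_D\otimes_{K_1}\kappa)\,dt$ modulo $\bar\Ii$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m(D)\ge0$ be the largest integer with $dt\in x^{m(D)}Q_D$. It vanishes for almost all $D$, and $m(D)\ge e(D)m(f(D))$. So the effective divisor $\sum m(D)D$ dominates its pull-back by $f$. Comparing degrees, it is zero. This is (1).

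If $D$ is vertical, take $a\in K_1$ of order $m\neq0$ along $D$. By (1), $x\,da/a\in Q_D\cap K\,dt=\Oo_D\,dt$. This element equals $m\,dx$ modulo $xQ_D$. The regular forms at $D$ are generated by $dx$ and the pull-backs of the regular forms at $f(D)$, so (2) follows from Nakayama's lemma.

In (3), $a$ is a unit in an \'etale extension of $\Oo_D$. So $da/a$ is regular. It is proportional to $dt$ modulo $\bar\Ii$, and (1) applies.
\end{proof}

\begin{cor}\label{trivial}
If $K_1=K$, the family is isotrivial.
\end{cor}

\begin{proof}
In this case $\Omega=\Ii\oplus K\,dt$, and the annihilator of $\Ii$ is spanned by an invariant vector field $\partial_t+v$. By Lemma \ref{lattice}(1), $v$ has no pole on $\P^k_\K$. Invariance reads $\partial_tf=v\circ f-D_zf\cdot v$. So the family is tangent to the conjugacy classes, and its map to the moduli space \cite{Le} is constant.
\end{proof}

\section{Stable families carry an invariant connection}\label{s3}

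This section is devoted to the following statement. It says that the canonical bundle has an invariant rational connection along the annihilator of $\Ii$.

\begin{teo}\label{connection}
If $f$ is stable, there is $w\in\Omega/\Ii$ such that $w=\sigma w+d\log\jac$.
\end{teo}

We begin with an algebraicity criterion for a single complex endomorphism $f$. Let $M$ be an invertible $m\times m$ matrix of rational functions. If $s$ is a germ at $f(a)$ of a meromorphic map to $\P^{m-1}$, we define the germ $f^\#s=M\cdot(s\circ f)$ at $a$. If $a$ is not critical for $f^n$, then $(f^\#)^n$ is a bijection from germs at $f^n(a)$ to germs at $a$. We denote its inverse by $f^n_\#$.

\begin{prop}\label{algebraic}
Let $B\subset\C^k$ be a ball meeting $J$ and $s:B\dashrightarrow\P^{m-1}$ a meromorphic map. Assume that $f^n_\#s_a=s_{f^n(a)}$ whenever $a$ and $f^n(a)$ are in $B\cap J$ and $a$ is not critical for $f^n$. Then $s$ is rational and $f^\#s=s$.
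\end{prop}

\begin{proof}
\emph{Step 1: extension to $\P^k\setminus\mathcal E$.} We claim that
\begin{equation}\label{eq_single}
f^p_\#s_a=f^q_\#s_b\qquad\text{if } a,b\in B\text{ and } f^p(a)=f^q(b)=x\notin PC.
\end{equation}
Fix $x^*\in B\cap J\setminus PC$, a ball $B'\Subset B$ with $\mu(B')>0$, and $\eps>0$. For each $y\in\{a,b,x\}$, choose a disc $\Delta_y$ as in Theorem \ref{known}(3) which contains $y$ and $x^*$. We can take $\Delta_a$ and $\Delta_b$ inside $B$. Call a point of $f^{-n}(y)$ \emph{good for $y$} if it lies on one of the inverse branches given by that theorem.

Let $n$ be large and $c\in B'$ be good for $y$. The whole branch through $c$ lies in $B$, so $f^n_\#s_c$ extends meromorphically along $\Delta_y$. By assumption, its germ at $x^*$ is $s_{x^*}$. Thus $f^n_\#s_c$ is the continuation of $s_{x^*}$ along $\Delta_y$. For $y=a$, this continuation is $s_a$.

The set $f^{-n}(a)\cap B'$ has at least $(\mu(B')-o(1))d^{kn}$ points. At most $\eps(1+d^{kp})d^{kn}$ of them fail to be good for $a$ or for $x$. If $\eps$ is small, one of them is good for both. So $f^p_\#s_a$ is the continuation of $s_{x^*}$ along $\Delta_x$. The same holds for $b$, with the same disc $\Delta_x$, and \eqref{eq_single} follows.

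Locally $f^n$ is a finite branched covering. By \eqref{eq_single}, the push-forward of $s$ is single-valued, hence meromorphic on $f^n(B)$, and these maps agree on overlaps. By Theorem \ref{known}(1), the sets $f^n(B)$ cover $\P^k\setminus\mathcal E$. Levi's theorem then extends $s$ to $\P^k\setminus H$, where $H$ is the union of the hypersurfaces in $\mathcal E$. We have $f^\#s=s$. If $H$ is empty, the proof is finished.

\emph{Step 2: growth near $H$.} Passing to an iterate, we can assume that an equation $h$ of $H$ satisfies $h\circ F=h^d$. The function $u=G_F-\frac1{\deg h}\log|h|$ is a continuous exhaustion of $\P^k\setminus H$, with $dd^cu=T$ and $u\circ f=du$. Hence $u\ge0$, and $u=0$ on $J$ by the invariance of $\mu$. Set $\eta=s^*\omega_{FS}$ and
\[N(R)=\int(R-u)^+\,\eta\wedge T^{k-1}.\]
Since $f^*T=dT$ and $f$ has topological degree $d^k$, we have $N(dR)=\int(R-u)^+f^*\eta\wedge T^{k-1}$.

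Write $s\circ f=M's$, where the entries of $M'$ are homogeneous polynomials of the same degree $m'$. If $\hat s$ is a local reduced lift of $s$, the function
\[\varphi=\log\frac{\|M'\hat s\|}{\|\hat s\|}-m'G_F\]
is well defined on $\P^k\setminus H$ and bounded above. It is locally a difference of psh functions, hence $\mu$-integrable. The vector $M'\hat s$ is a holomorphic multiple of a reduced lift of $s\circ f$, so $f^*\eta\le\eta+m'T+dd^c\varphi$. Moreover $dd^c(R-u)^+\wedge T^{k-1}=\mu_R-\mu$, where $\mu_R=dd^c\max(u,R)\wedge T^{k-1}$ is a probability measure with compact support. Integrating by parts, we get
\[N(dR)\le N(R)+m'R+\sup\varphi-\int\varphi\,d\mu .\]
Hence $N(R)=O(R)$, that is, $\eta\wedge T^{k-1}$ has finite mass.

The exhaustion $u_0=\log\|\cdot\|-\frac1{\deg h}\log|h|$ differs from $u$ by a bounded function. Stokes' theorem applied to $\max(u_0,2u-c)$, with $c\to\infty$, shows that $\eta\wedge\omega_{FS}^{k-1}$ also has finite mass. By Crofton's formula and Bishop's theorem, the preimage by $s$ of almost every hyperplane is algebraic. So almost every ratio of two linear forms in $s$ has at least three algebraic level sets. By the Picard--Thullen theorem such a ratio extends meromorphically across $H$. Thus $s$ is rational.
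\end{proof}

We return to the family and work at $\lam_0$. The next lemma shows that $\Ii$ contains all the local analytic relations satisfied by the vectors $\xi_p$.

\begin{lemma}\label{relations}
Let $x\in J$ and let $\theta$ be a germ at $x$ of a holomorphic section of $T^*(\Lambda\times\P^k)$ over $\{\lam_0\}\times\P^k$. If $\theta(\xi_p)=0$ for all $p\in\mathcal R$ near $x$, then $\theta$ is a combination of elements of $\Ii$ with meromorphic coefficients.
\end{lemma}

\begin{proof}
Let $I_x$ be the span of all such germs over the field of meromorphic germs at $x$. By Lemma \ref{largest}, it contains $\Ii$. Choose $x_1\in J$ where $\dim I_x$ is maximal. A basis of $I_{x_1}$ made of such germs is defined, and annihilates all the $\xi_p$, on some ball $B$. By maximality it is a basis of $I_x$ for all $x\in B\cap J$. Since $Df(\xi_p)=\xi_{f(p)}$, we have $f^*I_{f(x)}\subset I_x$. So the Pl\"ucker coordinates of this basis satisfy the hypothesis of Proposition \ref{algebraic}, and $I_{x_1}$ comes from an invariant subspace of $\Omega$.

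This subspace does not contain $dt$. Otherwise a non-zero holomorphic germ would vanish on $\mathcal R$, hence on $J$, near $x_1$. By Lemma \ref{largest}, $\dim I_{x_1}\le\dim\Ii$. Therefore $\Ii$ spans $I_x$ for every $x\in J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{connection}]
For $p\in\mathcal R\cap\C^k$, let $g_p$ be the local inverse branch of the return map of $f$ along $p(\lam)$, and let $c_p(\lam)$ be its Jacobian at $p(\lam)$. Since $g_p$ is contracting, the forms $c_p^{-m}(g_p^m)^*(dz_1\wedge\dots\wedge dz_k)$ converge near $(\lam_0,p)$. The limit is a holomorphic volume form $\Theta_p$ on the fibres of $\Lambda\times\P^k\to\Lambda$, and $g_p^*\Theta_p=c_p\Theta_p$.

Fix $o\in\mathcal R\cap\C^k\setminus PC_{l_0}$ and a small ball $B$ centred at $o$. Write $\Theta_o=\vartheta\,dz_1\wedge\dots\wedge dz_k$ and set $w=d\log\vartheta$, where the differential is taken in $(\lam,z)$. Let $a$ and $x=f^n(a)$ be in $B\cap J$, with $a$ not critical for $f^n$. Let $\alpha$ be the inverse branch of $f^n$ sending $x$ to $a$, and put $\rho=\alpha^*\Theta_o/\Theta_o$. We claim that, for $p\in\mathcal R$ near $x$,
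\begin{equation}\label{eq_match}
\lam\mapsto\rho(\lam,p(\lam))\quad\text{is constant near }\lam_0.
\end{equation}

By Lemma \ref{generic}(2), some inverse branch $\beta$ of an iterate of $f$ sends a neighbourhood of $o$ into a small neighbourhood of $p$. Consider the two inverse branches
\[g_p^m\circ\beta\circ g_o^m\circ\alpha\qquad\text{and}\qquad g_p^m\circ\beta\circ g_o^m.\]
For large $m$ they are defined on a fixed neighbourhood of $(\lam_0,p)$, where they converge uniformly to $p(\lam)$. So they have attracting fixed points $p_m(\lam)$ and $p'_m(\lam)$, which tend to $p(\lam)$. At $\lam_0$ these points are limits of preimages of $p$, so they belong to $\mathcal R$. By Lemma \ref{constant}, the Jacobians of the two branches at their fixed points do not depend on $\lam$. With $b=\beta^*\Theta_p/\Theta_o$, the quotient of these Jacobians is
\[\rho(p_m)\,\frac{b(g_o^m\alpha(p_m))}{b(g_o^m(p'_m))}.\]
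It tends to $\rho(\lam,p(\lam))$, which proves \eqref{eq_match}.

By \eqref{eq_match} and Lemma \ref{relations}, $d\log\rho$ vanishes modulo $\Ii$. Pulling back by $f^n$, we obtain
\[w=(f^n)^*w+d\log\jac f^n\quad\text{modulo }\Ii,\text{ near }a.\]
Choose a basis of $\Omega/\Ii$. The affine map $w\mapsto\sigma w+d\log\jac$ then acts on $s=[1:w]$ as an operator $f^\#$. Proposition \ref{algebraic} shows that $w$ is rational modulo $\Ii$ and is fixed by this map.
\end{proof}

\section{Parabolic fibrations}\label{s4}

\subsection{Residues of the connection}

We need a form of the Darboux--Jouanolou theorem \cite{Jo}, whose short proof we recall.

\begin{lemma}\label{darboux}
Let $V$ be a normal variety over a subfield $E$ of $\bar K$. Let $\zeta_1,\dots,\zeta_s$ be rational vector fields on $V$ whose only common first integrals are the elements of $E$. Then only finitely many prime divisors of $V$ are tangent to all the $\zeta_i$.
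\end{lemma}

\begin{proof}
The coefficients of the minimal polynomial of a first integral are first integrals. So we can extend the scalars to $\bar E\simeq\C$, and take $V$ smooth and projective. Suppose that there are infinitely many tangent divisors, and discard those which are poles of some $\zeta_i$. As $H^2(V,\C)$ has finite dimension, the closed logarithmic $1$-forms $\omega$ with poles on the remaining ones form a space of infinite dimension. The poles of the functions $\omega(\zeta_i)$ are bounded by a fixed divisor. So the forms which annihilate all the $\zeta_i$ make up a subspace $W$ of infinite dimension.

The Lie derivatives along the $\zeta_i$ vanish on $W$. Take $\omega_1,\dots,\omega_q\in W$ independent over $\C(V)$, with $q$ maximal, and write $\omega\in W$ as $\sum a_j\omega_j$. Then $\zeta_i(a_j)=0$, so the $a_j$ are constants. This gives $\dim W=q$, a contradiction.
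\end{proof}

\begin{prop}\label{parabolic}
If $f$ is stable, it is parabolic along the fibres of the two rational maps defined by the subfields $\K K_0$ and $K_1$ of $K$.
\end{prop}

\begin{proof}
Set $\Ss=\Ii$ in the first case and $\Ss=\Ii+K\,dt$ in the second. Let $Z$ be the corresponding normalized generic fibre; its function field is $K$. For a prime divisor $D$ of $Z$ with uniformizer $x$, let $\Omega_D\subset\Omega$ be the $\Oo_D$-module generated by the regular forms and $dx/x$. It is generated by $\sigma\Omega_{f(D)}$, and $\res_D\circ\,\sigma=e(D)\,\sigma\circ\res_{f(D)}$.

Call $D$ \emph{transverse} if $\res_D$ vanishes on $\Ss\cap\Omega_D$. The residue is then defined on the image of $\Omega_D$ in $\Omega/\Ss$. As $\Ss$ is invariant, $D$ is transverse if and only if $f(D)$ is.

Almost all divisors are transverse. Indeed, if $D$ is not, every derivation which annihilates $\Ss$ and is regular at $D$ is tangent to $D$. In the second case we apply Lemma \ref{darboux} to $Z$ over $K_1$. In the first case we apply it to a model of $K^\flat$ over $K_0$. This suffices because almost all divisors of $Z$ lie over divisors of this model, in a finite-to-one and unramified way.

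Let $w$ be the image in $\Omega/\Ss$ of the form given by Theorem \ref{connection}. Choose $u_D\in K^*$ so that $u_D\,dt\wedge dz_1\wedge\dots\wedge dz_k$ generates $\det\Omega_D$, and put $w_D=w-d\log u_D$. The function $\sigma(u_{f(D)})\jac/u_D$ is a unit of $\Oo_D$. Hence $w_D-\sigma w_{f(D)}$ is the class of a regular form. Call $D$ \emph{good} if it is transverse and $w_D$ lies in the image of $\Omega_D$. Then $D$ is good if and only if $f(D)$ is, and in this case
\begin{equation}\label{eq_res}
\res_Dw_D=e(D)\,\sigma\big(\res_{f(D)}w_{f(D)}\big).
\end{equation}

Outside a finite set $\mathcal B$ of divisors, $D$ is transverse, $w$ is regular and we can take $u_D=1/x$. Such a divisor is good, with residue $1$. Put $\nu(D)=\infty$ if $D$ and all its iterated preimages belong to $\mathcal B$. These divisors form a finite backward invariant set. Since $f$ is surjective on divisors, this set is totally invariant. Any other divisor $D$ is an iterated image of a divisor outside $\mathcal B$. By \eqref{eq_res}, it is good and its residue is $1/\nu(D)$ for some positive integer $\nu(D)$. Now \eqref{eq_res} is exactly \eqref{eq_nu}.
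\end{proof}

\subsection{Periodic fibres}

In this subsection $f$ is parabolic along the fibres of a map $\pi:\P^k\dashrightarrow Y$ whose general fibre is irreducible of dimension $r\ge1$. We identify $\K$ with $\C$ by an arbitrary isomorphism.

Over a Zariski open subset of $Y$, the pair $(Z,\nu)$ spreads out to a family of normal projective varieties $Z_y$, finite over $\P^k$, with functions $\nu$ on their divisors. Let $Z_y^\circ$ be the smooth locus of $Z_y$ minus the divisors with $\nu\ne1$. After shrinking the open set, the family is topologically locally trivial together with its singular locus and these divisors. We can also assume that $f$ induces finite maps $Z_y\to Z_{g(y)}$ which satisfy \eqref{eq_nu}.

So there is a proper algebraic set $V\subset\P^k$ with the following property. If $x$ has period $q$ and its orbit avoids $V$, then $\pi$ is a submersion at $x$ and $x\in Z_y^\circ$ for $y=\pi(x)$. Moreover $f^q$ induces an endomorphism $h$ of $Z_y$, of degree $d^{qr}$, which fixes $x$ and satisfies \eqref{eq_nu}.

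\begin{lemma}\label{normal}
\begin{enumerate}
\item We have $h^{-1}(Z_y^\circ)\subset Z_y^\circ$, and every $h^n$ is an unramified covering over $Z_y^\circ$.
\item Let $\varphi$ be a holomorphic map from a manifold to $Z_y$. The holomorphic maps $\varphi'$ such that $h^n\circ\varphi'$ equals $\varphi$ or $h^n\circ\varphi$ for some $n$ form a normal family.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point follows from \eqref{eq_nu} and the purity of the branch locus. The second is Ueda's argument \cite{Ued}. On a ball, compose $\varphi$ and $\varphi'$ with $Z_y\to\P^k$ and lift them to maps $\hat\varphi,\hat\varphi'$ into $\C^{k+1}\setminus\{0\}$. We can normalize $\hat\varphi'$ so that $F^{qn}\circ\hat\varphi'$ equals $\hat\varphi$ or $F^{qn}\circ\hat\varphi$. Then $|G_F\circ\hat\varphi'|\le|G_F\circ\hat\varphi|$. We conclude by Montel's theorem and the finiteness of $Z_y\to\P^k$.
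\end{proof}

\begin{prop}\label{nilpotent}
For general $y$, the group $\pi_1(Z_y^\circ)$ has an infinite virtually nilpotent quotient in which the $\nu(D)$-th power of a meridian of $D$ is trivial whenever $\nu(D)<\infty$.
\end{prop}

\begin{proof}
By local triviality it is enough to treat one fibre. By Lemma \ref{generic}(1), we can take $x$, $y$ and $h$ as above with $x$ repelling. The Poincar\'e--Dulac theorem gives an automorphism $N$ of $\C^r$ and a holomorphic map $\psi:\C^r\to Z_y$ such that
\[\psi\circ N=h\circ\psi,\qquad\psi(0)=x,\]
and $N^{-n}\to0$ exponentially fast on compact sets. We can assume that $\psi$ embeds a neighbourhood of the closed ball $\mathbb B$ of radius $2$ into $Z_y^\circ$. Since $\psi=h^n\circ\psi\circ N^{-n}$, the map $\psi$ has discrete fibres and is \'etale over $Z_y^\circ$. By \eqref{eq_nu}, its ramification index along any hypersurface lying over a divisor $D$ is $\nu(D)$. Let
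\[\Gamma=\{\gamma\in\operatorname{Aut}(\C^r):\psi\circ\gamma=\psi\}.\]

\emph{Step 1: every biholomorphic germ $\gamma$ with $\psi\circ\gamma=\psi$ extends to an element of $\Gamma$.} The ramification indices of $h^n$ over $D$ divide $\nu(D)$. So the normalized fibre product of $\psi$ and $h^n$ is a finite cover of $\C^r$, unramified in codimension one. By purity it is a trivial covering. Hence every local lift of $\psi$ through $h^n$ extends to $\C^r$. This applies to $\psi_n=\psi\circ N^{-n}\circ\gamma$. The sequence $\psi_n$ is normal and tends to $x$ on an open set, hence everywhere. On any ball and for large $n$, the map $N^n\circ(\psi|_{\mathbb B})^{-1}\circ\psi_n$ extends $\gamma$. The same holds for $\gamma^{-1}$.

\emph{Step 2: $\Gamma$ is a quotient of $\pi_1(Z_y^\circ)$.} On the universal cover of $Z_y^\circ$, the inverse branches of $h^n$ fixing $x$ are well defined and form a normal family. So they converge to $x$, and the image of $\psi$ contains $Z_y^\circ$. By Step 1, $\Gamma$ acts simply transitively on the fibres over $Z_y^\circ$. Thus $\psi^{-1}(Z_y^\circ)\to Z_y^\circ$ is a connected Galois covering with group $\Gamma$. In particular $\Gamma$ is finitely generated. It is infinite, because $\psi^{-1}(x)$ contains $N^n\psi^{-1}(h^{-n}(x))$ for all $n$.

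If a loop at $x$ represents $\gamma$, its lift by $h^n$ starting at $x$ ends at $\psi(N^{-n}\gamma(0))$. If all these lifts are closed, then $\gamma(0)=0$, so $\gamma$ is trivial. This is the case for the $\nu(D)$-th power of a meridian of $D$.

\emph{Step 3: $\Gamma$ has polynomial growth.} For $\gamma\in\Gamma$ set $\gamma_n=N^{-n}\gamma N^n$. We have $h^n\circ\psi\circ\gamma_n=h^n\circ\psi$, so the maps $\psi\circ\gamma_n$ are equicontinuous, uniformly in $\gamma$ and $n$. Since $\psi$ is injective on $\mathbb B$, there is a fixed ball around $0$ which is sent into $\mathbb B$ by every $\gamma_n$ with $\|\gamma_n(0)\|<1$. On a smaller ball these maps are uniformly Lipschitz.

Fix a finite symmetric set of generators. There are $C>0$ and $\delta<1$ such that $\|s_n(0)\|\le C\delta^n$ for each generator $s$. Since $(\gamma s)_n(0)=\gamma_n(s_n(0))$, an induction on the word length gives $c>0$ such that $\|\gamma_n(0)\|<1$ for large $n$ and all $\gamma$ of length at most $c\delta^{-n}$. On these elements, the map $\gamma\mapsto\psi(\gamma_n(0))\in h^{-n}(x)$ is injective. So there are at most $(\deg h)^n$ of them. By Gromov's theorem \cite{Gr}, $\Gamma$ is virtually nilpotent.
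\end{proof}

\subsection{Proof of Theorem \ref{B}}

Assume that $f$ is stable. The field $K_0$ is finitely generated over $\C$ and stable under $\sigma$, so it defines a complex variety $Y$ with a rational self-map $g$. As $dt\notin\Ii$, the function $t$ is transcendental over $K_0$. So $\P^k_\K\dashrightarrow Y_\K$ is dominant, and Proposition \ref{parabolic} applies.

Conversely, let $\pi$ and $g$ be as in the statement. Let $x\in\P^k(\K)$ be a fixed point of $f^n$ without the eigenvalue $1$, whose orbit avoids a suitable proper algebraic set. By Lemma \ref{generic}(1), there are $(1-o(1))d^{kn}$ such points. The number $\det D_xf^n$ is the product of the Jacobian of $g^n$ at $\pi(x)$ and of the Jacobian along the fibre. The first factor belongs to $\C\subset\K$, because $\pi(x)$ is an isolated fixed point of a map defined over $\C$. By Lemma \ref{normal}, the inverse branches along the fibre which fix $x$ are defined on a common neighbourhood and form a normal family. So the second factor has modulus at least $1$ under \emph{every} isomorphism $\K\simeq\C$. It is therefore algebraic over $\Q$.

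Consider the monic polynomial whose roots are the numbers $\det D_xf_\lam^n$, where $x$ runs over all fixed points of $f^n_\lam$. We have shown that it has a factor of degree $(1-o(1))d^{kn}$ which does not depend on $\lam$. The numbers $\frac1n\log^+|\det D_xf^n_\lam|$ are bounded for each $\lam$. So Theorem \ref{known}(4) shows that $L$ is constant. \qed

\section{Rigidity of stable families}\label{s5}

In the first three subsections, $f$ is stable and not isotrivial. By Corollary \ref{trivial}, the generic fibre $Z$ defined by $K_1$ has dimension $r\ge1$. By Proposition \ref{parabolic}, it carries a function $\nu$. The geometric generic fibre $Z_\kappa$ has function field $K'=\kappa K$.

\subsection{A finite cover of the generic fibre}

Let $P$ be the normalization of $Z_\kappa$ in a finite extension of $K'$. We call \emph{unit} of $P$ a non-zero rational function whose zeros and poles lie over divisors with $\nu=\infty$.

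\begin{lemma}\label{cover}
There is a finite extension $K''$ of $K'$, stable under $\sigma$ and $\Gal(\bar K/K)$, such that the corresponding variety $P$ has a non-zero Albanese variety or a unit which is not in $\kappa$.
\end{lemma}

Here the Albanese variety is that of a smooth projective model.

\begin{proof}
Call a finite cover of $Z_\kappa$ \emph{admissible} if its ramification indices over $D$ divide $\nu(D)$ whenever $\nu(D)<\infty$. A suitable isomorphism $\kappa\simeq\C$ identifies $(Z_\kappa,\nu)$ with a very general fibre. An infinite finitely generated virtually nilpotent group has a subgroup of finite index which surjects onto $\Z$. So Proposition \ref{nilpotent} gives an admissible cover and a non-zero class in $H^1(P^\circ,\Z)$, where $P^\circ$ is the part of the cover above $Z_\kappa^\circ$. This class vanishes on the meridians of the divisors lying over $\{\nu<\infty\}$. If the Albanese variety is zero, a multiple of the class is $\frac1{2\pi i}d\chi/\chi$ for an invertible regular function $\chi$ on $P^\circ$. This function is a non-constant unit.

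Both alternatives persist in larger covers. For each $m$, there are finitely many admissible extensions of $K'$ in $\bar K$ of degree at most $m$, and $\Gal(\bar K/K)$ permutes them. If $E$ is one of them, so is $\sigma(E)K'$, by \eqref{eq_nu} and Abhyankar's lemma. We take for $K''$ their compositum, with $m$ large.
\end{proof}

We fix such a field $K''$. Let $P^\sigma$ be the conjugate of $P$ by the automorphism $\sigma$ of $\kappa$. Then $\sigma$ induces a finite morphism $P\to P^\sigma$ which lifts $f$. It has degree $d^r$, because $P$ and $P^\sigma$ have the same degree with respect to $\Oo(1)$.

\subsection{Absence of units}

The next lemma is the analogue of a familiar property of the Frobenius morphism.

\begin{lemma}\label{sheaf}
A reflexive sheaf $\Nn$ on $\P^k$ with $f^*\Nn\simeq\Nn$ is a trivial vector bundle.
\end{lemma}

\begin{proof}
The graded module $\bigoplus_mH^0(\Nn(m))$ over the polynomial ring is finitely generated. The lift $F$ is flat and $F^{-1}(0)=\{0\}$, so this module is isomorphic to its pull-back by $F$. The pull-back of a minimal free resolution is a minimal free resolution in which all degrees are multiplied by $d$. So all the generators and relations have degree zero. By minimality, there are no relations.
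\end{proof}

\begin{prop}\label{nounit}
Every unit of $P$ belongs to $\kappa$.
\end{prop}

\begin{proof}
The divisors of $P$ over $\{\nu=\infty\}$ form a finite totally invariant set. So some power $\sigma^n$ pulls back each of them to a multiple of itself. Intersecting with $\Oo(1)^{r-1}$ shows that the factor is $d^n$. Hence every unit $\chi$ satisfies
\begin{equation}\label{eq_unit}
\sigma^n\chi\in\kappa^*\chi^{d^n}.
\end{equation}
Suppose that $\chi\notin\kappa$.

\emph{Step 1: we can assume that $\chi\in K'$.} For $\tau\in\Gal(K''/K')$ put $c_\tau=\tau\chi/\chi$. Define $\tau'$ in the same group by $\tau\sigma^n=\sigma^n\tau'$. By \eqref{eq_unit}, $\sigma^nc_{\tau'}=c_\tau^{d^n}$. If $\tau$ is periodic for the map $\tau\mapsto\tau'$, the field $\C(c_\tau)$ is thus stable under a power of $\sigma$. Either $c_\tau\in\K$ or Corollary \ref{star} applies, so $c_\tau\in\kappa$. Every $\tau$ is preperiodic, and the same relation gives $c_\tau\in\kappa$ for all $\tau$. The $c_\tau$ are then roots of unity, and a power of $\chi$ lies in $K'$.

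\emph{Step 2: an invariant sheaf.} Let $U$ be the group of units lying in $K'$. It is stable under $\sigma$ and $\Gal(\bar K/K)$, and $U/\kappa^*$ is finitely generated. The forms $dt$ and $d\chi/\chi$, for $\chi\in U$, span a subspace of $\bar\Omega/\bar\Ii$ which comes from an invariant subspace $N$ of $\Omega/\Ii$. We have $\dim N\ge2$, since $U\not\subset\kappa$.

For each prime divisor $D$ of $\P^k_\K$ we define an $\Oo_D$-lattice $N_D\subset N$. If $D$ is vertical, we put $N_D=N\cap Q_D$. If $D$ is horizontal, we consider the module generated over $\Oo_D\otimes_{K_1}\kappa$ by $dt$ and the forms $d\chi/\chi$, $\chi\in U$. It is finitely generated by Lemma \ref{lattice}(3). It is Galois invariant, so it descends to a lattice $N_D$.

In both cases $\sigma N_{f(D)}$ generates $N_D$. This follows from Lemma \ref{lattice}(2) in the vertical case, and from \eqref{eq_unit} and Lemma \ref{lattice}(3) in the horizontal case. Moreover $N_D=N\cap Q_D$ for almost all $D$. So these lattices are the stalks of a coherent reflexive sheaf $\Nn$, and $\sigma$ gives an isomorphism $f^*\Nn\to\Nn$ in codimension one. As $f$ is flat, $f^*\Nn$ is reflexive, and this is an isomorphism everywhere.

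\emph{Step 3: conclusion.} By Lemma \ref{sheaf}, $N=K\otimes_\K W$ with $W=H^0(\Nn)$. The space $W$ contains $dt$, and $\sigma$ acts linearly on it. Work at $\lam_0$ and take $p\in\mathcal R_q$ outside a proper algebraic set. Evaluation at $p$ identifies $W/\K\,dt$ with a subquotient of $T_p^*\P^k$, on which $\sigma^q$ acts as the transpose of $D_pf^q$. So $\sigma$ has an eigenvector $\theta\in W$ whose eigenvalue is not $1$. The preimage of $K\theta$ in $\Omega$ is invariant, strictly contains $\Ii$, and does not contain $dt$. This contradicts Lemma \ref{largest}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

By Lemma \ref{cover} and Proposition \ref{nounit}, the Albanese variety $A_1$ of $P$ is not zero.

Let $E$ be a finite extension of $K$ and $\Xi$ a Weil divisor on the normalization of $\P^k_\K$ in $E$. We set $\deg\Xi=(\Xi\cdot\Oo(1)^{k-1})/[E:K]$. This number is unchanged by extending $E$ and by Galois conjugation. By the projection formula, $\sigma$ multiplies it by $d$.

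\emph{Step 1: $A_1$ is defined over $\K$.} Recall that the geometric Faltings height of an abelian variety over $\bar K$ is the degree of the determinant of its Hodge bundle, computed on a model which is semiabelian in codimension one. In characteristic zero it is invariant under isogeny. It vanishes only for varieties defined over $\K$, because the Hodge line bundle is ample on the minimal compactification of the moduli space \cite[Chapter V]{FC}. The morphism $P\to P^\sigma$ induces an isogeny $A_1\to A_1^\sigma$. So the height of $A_1$ equals $d$ times itself, and $A_1=A_0\otimes_\K\kappa$ for some $A_0$ over $\K$.

\emph{Step 2: normalized maps to $A_0$.} An element $\alpha\in A_0(K'')$ is a rational map from $P$ to $A_1$, and it is regular on the smooth locus. Cut $P$ by $r$ hypersurfaces of degree $j$, so as to get a zero-cycle in the smooth locus, and sum $\alpha$ over this cycle. The sum does not depend on the hypersurfaces, since rational maps from a product of projective spaces to an abelian variety are constant. It equals $j^r\Sigma(\alpha)$, where $\Sigma(\alpha)\in A_0(\kappa)$ is the sum for $j=1$.

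The homomorphism $\Sigma$ commutes with $\Gal(\bar K/K)$. On $A_0(\kappa)$ it is the multiplication by the degree of $P$. Using the preimages by $f$ of general hyperplanes, we get $d^r\Sigma(\sigma\alpha)=d^r\sigma\Sigma(\alpha)$. Hence the group
\[\mathcal M=\{\alpha\in A_0(K''):\Sigma(\alpha)\text{ is torsion}\}/\text{torsion}\]
is stable under $\sigma$ and $\Gal(\bar K/K)$. It embeds with finite index in $A_0(K'')/A_0(\kappa)=\operatorname{End}(A_1)$. So it is free of finite rank $m\ge1$.

Lift a basis of $\mathcal M$ to a point $\alpha\in A_0^m(K'')$; it does not lie in $A_0^m(\kappa)$. It has finitely many Galois conjugates. After multiplying it by an integer, we therefore have
\[\sigma\alpha=\Phi\alpha,\qquad\tau\alpha=\Phi_\tau\alpha\quad\text{for }\tau\in\Gal(\bar K/K),\]
where $\Phi$ and the $\Phi_\tau$ are integer matrices, and the $\Phi_\tau$ form a finite group.

Let $\Ll$ be a symmetric ample line bundle on $A_0$. The function $\beta\mapsto\deg\beta^*\Ll$ is a positive definite rational quadratic form on $\mathcal M$. Its matrix $S$ satisfies $\Phi S\Phi^{\mathsf T}=dS$ and $\Phi_\tau S\Phi_\tau^{\mathsf T}=S$. So the ample class $S^{-1}\otimes\Ll$ on $A_0^m$ is invariant under the $\Phi_\tau$ and is multiplied by $d$ under $\Phi$.

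\emph{Step 3: the factor.} Let $A\subset A_0^m$ be the smallest subvariety defined over $\K$ which contains $\alpha$. Then $\K(A)=\K(\alpha)\subset\bar K$, and $\Phi$ and the $\Phi_\tau$ map $A$ onto itself. By Ueno's theorem \cite{Uen}, the quotient of $A$ by the identity component of its stabilizer is of general type. The surjective self-map that $\Phi$ induces on it thus has finite order. So its rational functions are elements of $\bar K$ fixed by a power of $\sigma$. Their polar divisors have degree zero, and they are constant. Hence the quotient is a point, and $A$ is a translate of an abelian subvariety. It has positive dimension, since $\alpha\notin A_0^m(\kappa)$.

Let $G$ be the group induced on $A$ by the $\Phi_\tau$, and let $\phi=\Phi|_A$. The field $\K(A/G)=\K(\alpha)\cap K$ is stable under $\sigma$. Its inclusion in $K$ is a Latt\`es factor of $f$.

\emph{Step 4: flexibility.} Suppose that $A\simeq A'\otimes_\C\K$ for a complex abelian variety $A'$. Composing with a translation, we can assume that the origin is a fixed point of $\phi$. Then $\phi$ is a group endomorphism, so it is defined over $\C$. The subfield $\C(A')$ of $\bar K$ is stable under $\sigma$, and $t$ is transcendental over it. By Corollary \ref{star} it lies in $\kappa$. This contradicts $\alpha\notin A_0^m(\kappa)$. \qed

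\subsection{Proof of Theorem \ref{C}}

Both kinds of families are stable, by Theorem \ref{B} with $Y$ a point. Conversely, let $f$ be stable and non-isotrivial, and let $A$ be as above.

\emph{The case $\dim A=2$.} Let $X$ be the normalization of $A$ in $K(\alpha)$. Then $\sigma$ induces a finite endomorphism $\tilde\phi$ of $X$ above the \'etale map $\phi$. The ramification divisor of $X\to A$ dominates its pull-back by $\tilde\phi$, whose degree is $d$ times larger. So it is zero. By purity $X\to A$ is \'etale, and $X$ is an abelian variety. The indeterminacy set of $X\dashrightarrow\P^2$ is backward invariant under $\tilde\phi$. It is empty, because backward orbits of $\tilde\phi$ are dense. A generically finite morphism from an abelian variety is finite. Since $K(\alpha)/K$ is Galois, $f$ is a Latt\`es map.

\emph{The case $\dim A=1$.} The Stein factorization of the factor is an irreducible invariant pencil. The previous argument, in dimension one, shows that its base map $g$ is a flexible Latt\`es map. By the theorem of Dabija and Jonsson \cite{DJ}, an irreducible invariant pencil is either a pencil of lines or a binomial pencil, and in the second case $g$ is conjugate to a polynomial. So we can write $f=[P(x,y):Q(x,y):R(x,y,z)]$ with $g=[P:Q]$. After a linear change of the coordinate $z$, the polynomial $R$ is monic of degree $d$ in $z$ and has no term in $z^{d-1}$.

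We claim that $K_1=\K$. Otherwise $K_1$ defines a second invariant pencil, different from the first because $\K(A)\not\subset\kappa$. Its base locus is non-empty and totally invariant. So the normalization of a general periodic member has a superattracting cycle. This member maps onto the base of the first pencil, and $g$ would have a superattracting cycle as well. This is impossible.

Thus $\nu$ is defined on the divisors of $\P^2$. For general $(x,y)$, the polynomial $z\mapsto R(x,y,z)$ is a covering of degree $d$ between two orbifolds on the affine line with the same signature. Their Euler characteristic $1-\sum(1-1/\nu)$ must vanish. So there is either one marked point $s$ with $\nu=\infty$, or two marked points $s\pm\sqrt q$ with $\nu=2$. Here $s$ and $q\neq0$ are homogeneous rational functions of $(x,y)$, of degrees $1$ and $2$.

In the second case $R$ is a Chebyshev polynomial up to affine changes of variable, and its leading coefficient gives $q(P,Q)=cq^d$ for a constant $c$. The zeros and poles of $q$ would form a non-empty finite totally invariant set for $g$, which is impossible. In the first case $R-s(P,Q)=(z-s)^d$. The coefficient of $z^{d-1}$ gives $s=0$, so $R=z^d$. \qed

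\subsection{Proof of Corollary \ref{D}}

Let $W$ be an irreducible locally closed subvariety of the space of endomorphisms of degree $d$. Suppose that all the algebraic families in $W$ are stable and that $W$ is not contained in a conjugacy class. Take a curve through a generic point of $W$, over a countable field of definition, and through a point not conjugate to it. All but countably many points of this curve are generic in $W$. By Theorem \ref{A}, one of them has a Latt\`es factor. Spreading it out, we see that all the generic points of $W$, and all the maps in a Zariski open subset of $W$, have a Latt\`es factor.

(1) The maps with a given Jacobian spectrum form an algebraic set, on which $L$ is constant by Theorem \ref{known}(4). Let $W$ be a component of the Zariski closure of those which have no Latt\`es factor. By the above, $W$ is contained in a conjugacy class.

(2) A map is postcritically finite when $PC_{l+1}=PC_l$ for some $l$. For each $l$ this is a constructible condition defined over $\Q$. So in an algebraic family of postcritically finite maps, the postcritical set of the generic member is algebraic. Locally, some constant graph then avoids the postcritical set, which implies stability \cite{BBD}. Theorem \ref{A} gives the first assertion. A postcritically finite map $f$ is a generic point of a variety $W$ defined over $\overline\Q$ and made of such maps. If $f$ has no Latt\`es factor, $W$ is contained in the conjugacy class of $f$. This class therefore has a point over $\overline\Q$.

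(3) For general $\lam$, the map $f_\lam$ has a Latt\`es factor. At a point of $\mathcal R_n(f_\lam)$ outside a fixed proper algebraic set, the derivative of $f^n_\lam$ has as a quotient the linear part of $\tau\circ\phi^n$ for some $\tau\in G$. This linear map multiplies a positive Hermitian form by $d^n$. By Lemma \ref{generic}(1), all but $o(d^{kn})$ points of $\mathcal R_n(f_\lam)$ thus have an eigenvalue of modulus $d^{n/2}$. By Lemma \ref{constant}, this holds for every $\lam$. Theorem \ref{known}(4), applied with $s=k$ and $s=k-1$, shows that the smallest exponent is at most $\frac12\log d$. The opposite inequality is Theorem \ref{known}(2). \qed

\end{document}
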